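\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\d{\partial}
\newcommand\R{\mathbb R}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\jb[1]{\langle #1\rangle}

\title{Nonlinear modulational stability of periodic\\
Kuramoto--Sivashinsky waves under bounded perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
{\bf 2020 MR Subject Classification}: 35B35, 35B10, 35L65.
\end{center}

\begin{abstract}
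Spectrally stable periodic traveling waves of the generalized
Kuramoto--Sivashinsky equation are known to be nonlinearly stable under
integrable perturbations. We remove all localization. If the Whitham system of
the wave satisfies the convexity conditions of Glimm and Lax, then any
perturbation that is small in $L^\infty$, modulo a slowly varying phase, remains
of the same order for all time. Changes of wave number and mean are allowed, and
the bound is optimal. Without the convexity conditions we obtain stability in
$L^2$. The proof constructs backward characteristics for the modulation
parameters from an adjoint equation, and shows that their bending is summable
over all scales near an extremal point.
\end{abstract}

\section{Introduction}

The generalized Kuramoto--Sivashinsky equation
\begin{equation}\label{ks}
u_t+\d_x^4u+\nu_3\d_x^3u+\nu_2\d_x^2u+\d_xf(u)=0,\qquad \nu_2>0,
\end{equation}
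is a standard model for flame fronts and falling films. Although its constant
states are unstable, it has bands of spectrally stable periodic waves. These
were found numerically \cite{FST,BJNRZ} and have been verified in the
Korteweg--de Vries limit \cite{JNRZ2,Ba}.

Barker, Johnson, Noble, Rodrigues and Zumbrun \cite[Theorem 1.1]{BJNRZ} proved
that such waves are nonlinearly stable, up to a modulation of the phase, under
perturbations small in $L^1\cap H^K$. For parabolic equations with conservation
laws, the theory was extended in \cite{JNRZ} to initial phase shifts with
derivative in $L^1\cap H^K$. There are also subharmonic \cite{JP} and
two-dimensional \cite{RW} versions. All these results draw decay from
integrability. For reaction--diffusion systems, de Rijk \cite{dR} and
Alexopoulos and de Rijk \cite{AdR} treat bounded perturbations and bounded phase
modulations. They use the Cole--Hopf transform, available because the modulation
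equation is scalar, and they leave changes of wave number open. For \eqref{ks},
conservation of mass turns the modulation equation into a $2\times2$ system. The
resulting obstacle to an $L^\infty$ theory is discussed in \cite[\S6.1]{Al}.

In this paper we prove stability in $L^\infty$. Bounded data may form shocks of
the modulation system at arbitrarily late times, so the result is a viscous
counterpart of the theorem of Glimm and Lax \cite{GL} on data of small
oscillation. We assume their conditions on the flux, which for the inviscid
problem were later relaxed in \cite{BCM}.

The proof has two halves. Each Riemann invariant is bounded on one side by an
approximate maximum principle, in the spirit of the invariant regions of
\cite{CCS}. We obtain it from Evans' nonlinear adjoint method \cite{Ev},
absorbing the higher-order terms with the dissipation of Fisher information
(cf.\ \cite{Mc}). This also yields substitutes for Dafermos' generalized
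characteristics \cite{Da}. For the opposite bounds, we show that in a region of
oscillation $\delta$ a characteristic bends by at most $\delta^{1+c}$ per dyadic
scale. In the backward cone of a point where the difference of the Riemann
invariants is nearly maximal, the oscillation improves as the scale grows, and
these errors become summable.

Section \ref{s:red} reduces \eqref{ks} to a modulation system. Section
\ref{s:proof} proves the main theorem, and Appendix \ref{a:L2} treats $L^2$
perturbations.

\subsection{Equations and assumptions}

Let $\bar u$ be a periodic traveling wave of minimal period $X=2\pi/\bar k$.
Adding a linear function to $f$, we may take it stationary. Let $\mathcal L$ be
the linearization of \eqref{ks} about $\bar u$, and let
$\mathcal L_\xi=e^{-i\xi x}\mathcal Le^{i\xi x}$, $|\xi|\le\bar k/2$, act on
$X$-periodic functions. We use the spectral conditions of \cite{BJNRZ}:
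\begin{itemize}
\item[(D1)] The spectrum of $\mathcal L$ lies in $\{\mathrm{Re}<0\}\cup\{0\}$.
\item[(D2)] The spectrum of $\mathcal L_\xi$ lies in
$\{\mathrm{Re}\le-c\xi^2\}$ for some $c>0$.
\item[(D3)] Zero has algebraic multiplicity two for $\mathcal L_0$.
\end{itemize}
The structural assumptions are also those of \cite{BJNRZ}, except that we take
$f$ smooth and do not require a Jordan block.
\begin{itemize}
\item[(H1)] $f\in C^\infty(\R)$.
\item[(H2)] The nearby periodic waves form a smooth family
$U(kx+\omega(W)t+\vartheta_0;W)$, where $W=(k,m)$ is near $\bar W$ and
$U(\cdot\,;W)$ is $2\pi$-periodic with mean $m$.
\item[(H3)] The two small eigenvalues $\Lambda_j(\xi)=-ia_j\xi+o(\xi)$ of
$\mathcal L_\xi$ have $a_1<a_2$.
\end{itemize}
The Whitham system \cite{NR} is
\[
W_t+F(W)_x=0,\qquad
F(W)=\Big(-\omega(W),\ \frac1{2\pi}\int_0^{2\pi}f(U(\vartheta;W))\,d\vartheta\Big).
\]
The matrix $F'(\bar W)$ has eigenvalues $a_1,a_2$; let $l_i,r_i$ be dual left and
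right eigenvectors. Our last assumption is the Glimm--Lax condition, in the form
given by Smoller and Johnson \cite{SJ}.
\begin{itemize}
\item[(G)] For a suitable orientation of $r_1,r_2$, one has
$l_iF''(\bar W)(r_j,r_j)>0$ for all $i,j\in\{1,2\}$.
\end{itemize}

\subsection{Main result}

We measure the distance from $\bar u$ locally, by
\[
d_u(x)=\inf_{h\in\R}\|u-\bar u(\cdot+h)\|_{L^\infty(x-X,x+X)}.
\]
For example, $u(x)=\bar u(x+\psi(x))+v(x)$ satisfies
$\|d_u\|_\infty\le C(\|\psi'\|_\infty+\|v\|_\infty)$.

\begin{theorem}\label{main}
Assume (H1)--(H3), (D1)--(D3) and (G). There are $E_*,C>0$ such that, if
$E_0:=\|d_{u_0}\|_{L^\infty}\le E_*$, then the solution of \eqref{ks} with
initial value $u_0$ is global and
\[
\|d_{u(t)}\|_{L^\infty}\le CE_0\qquad\text{for all }t\ge0.
\]
Moreover, there is a phase $\psi(x,t)$ such that, for all $t\ge0$,
\begin{equation}\label{phase}
\|u(\cdot,t)-\bar u(\cdot+\psi(\cdot,t))\|_{L^\infty}
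+\|(\psi_x,\psi_t)(\cdot,t)\|_{L^\infty}\le CE_0.
\end{equation}
\end{theorem}

Nearby waves with a different wave number or mean are admissible data. Hence the
bound is optimal: neither decay in time nor a bound on $\psi$ itself can hold.
The next statement needs no convexity. It covers, for instance, all perturbations
that are small in $H^1(\R)$.

\begin{theorem}\label{L2}
Assume (H1)--(H3) and (D1)--(D3). If $\|d_{u_0}\|_{L^2}$ is small enough, then
the solution is global and $\|d_{u(t)}\|_{L^2}\le C\|d_{u_0}\|_{L^2}$ for all
$t\ge0$.
\end{theorem}

\begin{remark}
We do not know whether (G) can be removed from Theorem \ref{main}. For the odd
waves of the classical equation ($f=u^2/2$, $\nu_3=0$), Galilean invariance gives
$F=(km,m^2/2+H(k))$, with sound speed $c(k)=\sqrt{kH'(k)}$. The numbers in (G)
can be normalized to $kc'+c$ for $i=j$ and $kc'-c$ for $i\ne j$, so (G) reads
$|kc'|>c$. In the fixed-period scaling of \cite[Table 1]{BJNRZ}, this holds if
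$c/\nu_2^2$ has positive derivative in $\nu_2$. That table gives
$c/\nu_2^2\approx0.13$, $0.71$, $0.98$, $1.15$, $1.25$, $1.32$ at $\nu_2=1.42$,
$1.46$, $1.52$, $1.57$, $1.63$, $1.69$. This is numerical evidence, not a proof,
that (G) holds on the whole stable band.
\end{remark}

\section{Reduction to a modulation system}\label{s:red}

Fix a small absolute constant $\sigma>0$. Let $M>0$ be a small parameter, and put
\[
\kappa=M^{80\sigma},\qquad T_0=\kappa^{-2}.
\]
We consider a solution satisfying
\begin{equation}\label{boot}
\|d_{u(t)}\|_\infty\le c_0M\qquad(0\le t\le T),
\end{equation}
where $c_0$ is a small fixed constant. Constants are independent of $M$ and $T$,
and $o(\cdot)$ refers to $M\to0$. We write $\jb x=(1+x^2)^{1/2}$.

\subsection{Spectral preparation}

A \emph{wave} is a function $U(kx+\vartheta_0;W)$. The tangent space to the
manifold of waves is
$\cE=\mathrm{span}(U_\vartheta,\ xU_\vartheta+U_k,\ U_m)$. By (D3), the
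generalized co-periodic kernel of each wave near $\bar u$ is spanned by
$U_\vartheta$ and $U_m$.

By \cite[Lemma 3.1]{BJNRZ}, $\Lambda_j=-ia_j\xi-b_j\xi^2+O(\xi^3)$ with $b_j>0$,
and there are dual eigenfunctions
\begin{equation}\label{eig}
\Phi_j=(i\xi)^{-1}\beta_{j1}e_1+\beta_{j2}e_2,\qquad
\tilde\Phi_j=i\xi\tilde\beta_{j1}\tilde e_1+\tilde\beta_{j2}\tilde e_2.
\end{equation}
Here $(e_j),(\tilde e_j)$ are dual bases of the critical spectral subspaces, and
$\Lambda_j,e_j,\tilde e_j,\beta,\tilde\beta$ are analytic near $\xi=0$. By
duality, $\beta(0)$ is invertible. Since
$\mathcal L(xU_\vartheta+U_k)\in\R U_\vartheta$, the function
$U_\vartheta+i\xi U_k$ is within $O(\xi^2)$ of the critical subspace. So, as in
\cite{JNRZ}, we may choose
\begin{equation}\label{eig2}
e_1=U_\vartheta+i\xi U_k+O(\xi^2),\quad e_2=U_m+O(\xi),\quad\text{whence}\quad
e^{i\xi x}\Phi_j\in\cE+O(\xi\jb x^2).
\end{equation}

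\subsection{Local wave parameters}

Let $\chi$ be a real even Schwartz function of integral one, whose Fourier
transform is constant near $0$ and supported in $|\xi|<\bar k/4$. Since $X$ is
minimal, there are integers $n_1,\dots,n_p$ with sum $1$ at which the Fourier
coefficients of $\bar u$ do not vanish. Translate each $U(\cdot\,;W)$ so that the
product of these coefficients is positive, and set
\[
\phi=\arg\prod_j\big((e^{in_j\bar k\cdot}\chi)*u\big),\qquad
W^0=\chi*(\phi_x,u),\qquad u^\perp=u-U(\phi;\phi_x,\chi*u).
\]
On a wave, these formulas return its phase, its parameters, and zero.

An \emph{observable} is a function obtained from $u$ by finitely many
compositions with smooth functions and convolutions with Schwartz kernels. A
kernel may depend smoothly on the values at $x$ of observables already
constructed. We cut off the smooth functions away from the values they meet on
waves, so that observables are defined for all bounded $u$. Their differentials
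at a point $x$ are bounded with respect to each norm
$\sup_y\jb{y-x}^{-N}|v(y)|$. Examples are $e^{i\phi}$, $\phi_x$, $W^0$, $u^\perp$
and, by \eqref{ks}, $\phi_t$. Whenever we differentiate an observable, the
$x$-derivatives fall on kernels, so the result is again an observable.

Put
\[
D_0(x)=\sup_y\jb{y-x}^{-10}\big(|u^\perp|+|\phi_{xx}|+|\chi*u_x|\big)(y).
\]
The wave $u^x$ having the same $(\phi,\phi_x,\chi*u)$ as $u$ at $x$ satisfies
$|u-u^x|(y)\le C\jb{y-x}^{12}D_0(x)$. Let $\cA_1$ be the class of observables
$\cF$ that vanish on all waves near $\bar u$. Let $\cA_2$ consist of those whose
differential $\cF'$ vanishes there too. By Taylor expansion about $u^x$, elements
of $\cA_j$ are $O(D_0^j)$. We call $\cF\in\cA_1$ \emph{slow} if the range of
$\cF'$ at each wave has Fourier support in $|\xi|\le\bar k/4$.

\begin{lemma}\label{l:mod}
There is an observable $W$, with $W-W^0\in\cA_1$, such that
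\begin{equation}\label{mod}
W_t+F(W)_x=\cV_x,\qquad \cV=B(W)W_x+P_x+Q.
\end{equation}
Here $B$ is smooth, $W_x$ and $P$ are slow, and $Q\in\cA_2$. Moreover,
$F'(\bar W)r_j=a_jr_j$ and $B(\bar W)r_j=b_jr_j$.
\end{lemma}

\begin{proof}
The first equation holds for $W^0$, with the slow observable
\[
\cV^0=F(W^0)-\chi*\big(-\phi_t,\ f(u)+u_{xxx}+\nu_3u_{xx}+\nu_2u_x\big).
\]
At a wave, the differentials considered here are operators $\cT$ that commute
with translation by a period and have smooth kernels decaying rapidly off the
diagonal. We use two facts about them. First, if the periodic function $\cT^*1$
vanishes, then $\cT=\d_x\cT_1$ with $\cT_1$ of the same type, as one sees by
integrating the kernel in $x$. Second, a smooth translation-equivariant family of
such operators that annihilates $\cE$ is the differential of an element of
$\cA_1$, namely of $x\mapsto\cT_{u^x}(u-u^x)(x)$.

Since $(\cV^0)'$ annihilates $U_\vartheta$ and $U_m$, each component of
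$((\cV^0)')^*1$ is orthogonal to both. Hence
$((\cV^0)')^*1=\mathcal L_0^*\zeta$ for a unique periodic $\zeta$ orthogonal to
both, where $\mathcal L_0$ now denotes the co-moving linearization about the
given wave. Let $k'$ be the differential of the first component of $W^0$. The
operator
\[
\cT v=\chi*(\zeta v)-\mathrm{mean}(\zeta U_k)\,k'v
\]
annihilates $\cE$ and has $\cT^*1=\zeta$. It is therefore the differential of a
slow observable $\mathcal R$, and $((\mathcal R_t)')^*1=\mathcal L_0^*\zeta$.

Set $W=W^0-\mathcal R_x$ and $\cV=\cV^0-\mathcal R_t+F(W)-F(W^0)$. Then
$(\cV')^*1=0$, so $\cV'=\d_x\cT_1$. The operator $\cT_1$ maps $\cE$ to constants.
Translating $xU_\vartheta+U_k$ by a period shows that $\cT_1U_\vartheta=0$. Thus
$\cT_1-BW'$ annihilates $\cE$ for a unique matrix $B=B(W)$, and it is the
differential of a slow observable $P$. This gives \eqref{mod}.

By \eqref{eig} and \eqref{eig2}, at $\bar u$ we have
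$W'(e^{i\xi x}\Phi_j)=e^{i\xi x}\hat W_j(\xi)$ with
$\hat W_j(0)=(\beta_{j1},\beta_{j2})(0)$, and $P'(e^{i\xi x}\Phi_j)=O(\xi)$.
Linearizing \eqref{mod} gives $(\Lambda_j+i\xi F'+\xi^2B)\hat W_j=O(\xi^3)$. So
$\hat W_j(0)$ is an eigenvector of $F'(\bar W)$ for $a_j$, and
$l_jB(\bar W)r_j=b_j$. Finally, replacing $W$ by $W+\mathsf CW_x$, with a
constant matrix $\mathsf C$, preserves the form \eqref{mod} and changes $B$ to
$B+[F',\mathsf C]$. Since $a_1\ne a_2$, this removes the off-diagonal entries of
$B(\bar W)$.
\end{proof}

Comparing the best translates of $\bar u$ on overlapping windows, and using the
waves $u^x$, gives
\begin{equation}\label{equiv}
\|W-\bar W\|_\infty+\|D_0\|_\infty\le C\|d_u\|_\infty,\qquad
d_u\le C(|W-\bar W|+D_0).
\end{equation}
The first bound holds for every observable that vanishes on the translates of
$\bar u$.

\subsection{Linearized bounds}

Let $K_t(y)=c\sum_jt^{-1/2}\jb{(y-a_jt)/\sqrt t}^{-8}$, with $c$ chosen so that
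$\int K_t=1$, and set
\[
K=K_{T_0},\qquad D(t)=K*D_0(t-T_0).
\]

\begin{lemma}\label{l:lin}
For $t\ge T_0$ we have $D_0\le C(|W_x|+\kappa D)\le CD$, and
$|\d_x\cF|\le C_\cF\kappa D$ for each slow $\cF$. For all $t\ge0$,
\begin{equation}\label{early}
\|D_0(t)\|_\infty\le C\big(E_0\jb t^{-1/2}+\kappa M\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{(i) The linear equation.} Let
$v=\psi U_\vartheta+\psi_xU_k+nU_m+v^\perp$, and put
$d=|\psi_{xx}|+|n_x|+|v^\perp|$. We claim that there are functions $Z_j$, with
$|Z_j|\le CK_t*d$, such that for $\cF\in\cA_1$ and $t\ge1$
\begin{equation}\label{linexp}
\cF'e^{t\mathcal L}v=\sum_js_j^\cF(0,x)Z_j(x,t)+O(t^{-1/2}K_t*d).
\end{equation}
Here $s_j^\cF$ is defined by
$\cF'(e^{i\xi x}\Phi_j)=i\xi e^{i\xi x}s_j^\cF(\xi,x)$; it is smooth by
\eqref{eig2}.

Move into $v^\perp$ the frequencies of $\psi,n$ away from zero and the remainders
in \eqref{eig2}. This changes $v^\perp$ by rapidly decaying kernels applied to
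$(\psi_{xx},n_x)$. The Bloch transform of $v$ becomes
$\check v=\hat\psi e_1+\hat ne_2+\check v^\perp$. With a cutoff $\varphi_0$ near
$\xi=0$, the critical part of $\cF'e^{t\mathcal L}v$ is
\[
\sum_j\int e^{i\xi x+\Lambda_jt}s_j^\cF(\xi,x)\,
i\xi\varphi_0(\xi)\langle\tilde\Phi_j,\check v\rangle\,d\xi .
\]
By \eqref{eig}, $i\xi\langle\tilde\Phi_j,\check v\rangle$ is a smooth combination
of $\xi^2\hat\psi$, $\xi\hat n$ and $\xi\check v^\perp$. Define $Z_j$ by omitting
the factor $s_j^\cF$. Integration by parts shows that a smooth symbol of the form
$O(\xi^p)\varphi_0e^{\Lambda_jt}$ has kernel $O(t^{-p/2}K_t)$. The rest of the
semigroup acts only on $v^\perp$. Its symbol decays exponentially in $t$ with all
$\xi$-derivatives, so its kernel is $O(e^{-ct}\jb{x-y}^{-8})$. This proves
\eqref{linexp}, which extends by truncation to bounded $d$. Keeping one factor
$\xi$ in the symbol gives also
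\begin{equation}\label{Zsup}
|Z_j|\le Ct^{-1/2}\|(\psi_x,n,v^\perp)\|_\infty .
\end{equation}

\emph{(ii) The nonlinear error.} Fix $(x_0,t')$ and let $0\le t-t'\le T_0$. Let
$\tilde v$ be the difference between $u$ and the wave solution issued from
$u^{x_0}(t')$. Linearize about the translate of $\bar u$ with the same phase at
$(x_0,t')$. Then
\[
\tilde v_t=\mathcal L\tilde v-(a\tilde v)_x,\qquad
|a|\le C\min\big(1,M(T_0+|x-x_0|)\big).
\]
Write $D_*=D_0(x_0,t')$. The usual parabolic estimate gives
$|\tilde v|\le Ce^{C(t-t')}\jb{x-x_0}^{12}D_*$.

For $\tau\ge1$, the kernels of $e^{\tau\mathcal L}\d_x^j$, $j\le1$, are bounded
both by $C_N\tau^{C_N}\jb{x-y}^{-N}$ and by $Ce^{C\tau-|x-y|}$. So for
$0<\tau\le T_0$ these operators have norm at most $C\tau^{-j/4}T_0^C$ on
$L^\infty$ with a fixed polynomial weight, or with the weight $e^{-|x-x_0|/T_0}$.
All exponents of $T_0$ here are absolute. Apply Duhamel's formula with the
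exponential weight. Use the parabolic estimate on $|x-x_0|\ge M^{-1/2}$, and
absorb the contribution of the complement, where $|a|\le CM^{1/2}$. This gives
$|\tilde v(x_0,t)|\le CT_0^CD_*$. Applying this at every point $x$ and comparing
the waves $u^x$ and $u^{x_0}$, we get
$|\tilde v|\le CT_0^C\jb{x-x_0}^{12}D_*$ everywhere.

At time $t'$ we have $\tilde v=v+O(M\jb{x-x_0}^{13}D_*)$, with $v$ as in (i). Here
$v^\perp=u^\perp$, and $\psi,n$ are the differences of $\phi,\chi*u$ from their
values on $u^{x_0}$, so that $d\le D_0(t')$. Duhamel's and Taylor's formulas now
give
\[
\cF(x_0,t)=\big(\cF'e^{(t-t')\mathcal L}v\big)(x_0)+O(MT_0^CD_*).
\]

\emph{(iii) Conclusion.} Take $t-t'=T_0$. As $D_*\le CT_0^5D(x_0,t)$ and $\sigma$
is small, we obtain $\cF=\sum s_j^\cF(0,x)Z_j+O(\kappa D)$ with $|Z_j|\le CD$. For
$\cF=W_x$, the coefficients are the independent vectors $\hat W_j(0)$. Hence
$|\cF|\le C(|W_x|+\kappa D)\le CD$ for every $\cF\in\cA_1$. If $\cF$ is slow,
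then $s_j^\cF$ does not depend on $x$, so $s_j^{\d_x\cF}(0,x)=0$ and
$|\d_x\cF|\le C\kappa D$. The bound on $D_0$ follows from these estimates, from
$|W_{xx}|\le C\kappa D$, and from $D(y)\le C\jb{y-x}^8D(x)$. For \eqref{early},
take $t'=\max(0,t-T_0)$ and use \eqref{Zsup}.
\end{proof}

\begin{lemma}\label{l:layer}
Let $t_1=M^{-2+\sigma/2}$. Then $|W-\bar W|\le CE_0+o(M)$ for $t\le2t_1$, and
$D\le M^{2-\sigma}$ for $t\ge t_1$.
\end{lemma}

\begin{proof}
Write \eqref{mod} as $W_t+F'(\bar W)W_x-B(\bar W)W_{xx}=\mathcal N_x+P_{xx}$,
where $\mathcal N=O(M^2)$ and $\mathcal N_x=O(MD_0)$. The left side consists of
two convected heat operators. Hence
\[
\|W(t)-\bar W\|_\infty\le CE_0+CM^2\sqrt t
+C\int_0^t\jb{t-t'}^{-1}\|D_0(t')\|_\infty dt',
\]
and \eqref{early} gives the first claim. With $\tau=M^{-2+\sigma}$ and
$t\ge2\tau$, we have likewise
\[
\|W_x(t)\|_\infty\le CM\tau^{-1/2}
+C(M\sqrt\tau+\kappa\log\tau)\sup_{[t-\tau,t]}\|D\|_\infty .
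\]
By Lemma \ref{l:lin}, it follows for $t\ge3\tau$ that
$\|D(t)\|_\infty\le CM^{2-\sigma/2}+CM^{\sigma/2}\sup_{[t-2\tau,t]}\|D\|_\infty$.
Iterating $O(1/\sigma)$ times proves the second claim.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

\subsection{Nonlinear preparations}

Let $w=(w_1,w_2)$ be Riemann coordinates for $F$, centered at $\bar W$, with
$\d_iW(0)=r_i$. Here $\d_i=\d/\d w_i$. Let $\lambda_1<\lambda_2$ be the
characteristic speeds, and put $z=w_x$. By (G) we can normalize
$\d_i\lambda_i(0)=1$. We choose $c_0$ so that $|w|\le M/10$.

Suppose $T>2t_1$, and move the origin of time to $2t_1$. Then
$M_0:=\|w(0)\|_\infty\le CE_0+o(M)$. For $-2T_0\le t\le T$, Section \ref{s:red}
provides \eqref{mod} and
\begin{gather}
|z|+|P|\le CD,\quad |z_x|+|P_x|+|\cV_x|\le C\kappa D,\quad
|Q|\le CD^2,\quad D\le M^{2-\sigma},\label{est}\\
D(t)^2\le CK*(|z|^2+\kappa^2D^2)(t-T_0).\label{slave}
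\end{gather}
By parabolic regularity, all derivatives of $w$ are bounded. These facts and (G)
are invariant under $x\mapsto-x$, $(w_1,w_2)\mapsto(-w_2,-w_1)$. So each
statement about the first family has a mirror image for the second.

Given a base point $p_0=(x_0,t_0)$, let a star denote values at $p_0$, and put
\[
v_i=(\d_i\lambda_i)^*(w_i-w_i^*),\qquad \Delta=\lambda_2^*-\lambda_1^* .
\]
Define $Y_i$ by $Y_i(p_0)=0$ and
\[
dY_i=dx-\lambda_i^*dt+
\Big(\frac{\d_j\lambda_i}{\lambda_j-\lambda_i}\nabla w_j\Big)^*\cdot
\big[(W-W^*)dx-(F-F^*-\cV)dt\big],\qquad j\ne i.
\]
The right side is closed by \eqref{mod}. Its coefficient is chosen so that
\begin{equation}\label{Y}
\d_xY_i=1+O(|v|),\qquad(\d_t+\lambda_i\d_x)Y_i=v_i+O(|v|^2+D).
\end{equation}

Entropy pairs solve $\d_iq=\lambda_i\d_i\eta$, and $\eta$ can be prescribed on
the two axes $v_i=0$ (a Goursat problem; see \cite[Ch.~XII]{Da}). They satisfy
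\begin{equation}\label{ent}
\eta_t+(q-\nabla\eta\cdot\cV)_x=-\nabla^2\eta(W_x,\cV),
\end{equation}
where $\nabla$ acts in $W$. We use two of them. The data $v_1$ give a pair with
\begin{equation}\label{eta1}
\eta_1=v_1+O(|v|^2),\qquad q_1-\lambda_1\eta_1=-\tfrac12v_1^2+O(|v|^3).
\end{equation}
The data $|v|^2/2$ give $\eta=\frac12|v|^2+O(|v|^3)$ and
$q=\frac12\sum\lambda_i^*v_i^2+O(|v|^3)$. For this pair, the right side of
\eqref{ent} is $-\sum b_iz_i^2+O(\kappa D^2)$. Put $d\mu=D^2dx\,dt$.

\begin{lemma}\label{l:ent}
Let $M^{-2}\le L\le R$.
\begin{itemize}
\item[(i)] Any set of diameter $O(R)$ in $\{-T_0\le t\le T\}$ has $\mu$-measure
$O(M^2R)$.
\item[(ii)] Let $0\le\varphi\le1$ be supported in such a set, within
$\{0\le t\le T\}$. Suppose its gradient is $O(1/L)$ and is supported on an area
$O(LR)$. Then
\[
c\int\varphi\,d\mu\le\iint(\eta\varphi_t+q\varphi_x)+CM^2RL^{-1/2}.
\]
\end{itemize}
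\end{lemma}

\begin{proof}
For (i), test \eqref{ent} with a translate of $\varphi=\jb{x/R}^{-2}$ on a time
interval of length $O(R)$. This gives
$\iint\varphi|z|^2\le CM^2R+C\kappa\int\varphi\,d\mu$. By \eqref{slave} and
\eqref{est}, $\int\varphi\,d\mu\le C\iint\varphi|z|^2+CM^2R$, and (i) follows.

For (ii), test in the same way. The term $\iint\varphi_x\nabla\eta\cdot\cV$ is
$O(M^2RL^{-1/2})$ by (i) and Cauchy--Schwarz. Transposing the convolution and
delay in \eqref{slave} changes $\varphi$ by at most a translate of
$CT_0L^{-1}\jb{x/R}^{-2}$. By (i), this costs $O(M^2RT_0/L)$.
\end{proof}

Call $(x,t)$ \emph{$\ell$-regular} if $t\ge\ell$ and $|w_x|+|w_t|\le\ell^{-2}$ on
$[x-\ell,x+\ell]\times[t-\ell,t]$. A point where this inequality fails carries
$\mu$-mass at least $c\ell^{-8}$ in its unit ball. By Lemma \ref{l:ent}(i), for
$R\ge\ell\ge M^{-2}$,
\begin{equation}\label{bad}
\text{the non-regular points in a set of diameter $O(R)$ have area }O(\ell^{10}R).
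\end{equation}
We work in one of two settings:
\begin{itemize}
\item[(a)] $\delta=M$, $\cB=\emptyset$, $R_*=M^{-3+40\sigma}$ and
$R^*=M^{-3+36\sigma}$;
\item[(b)] $\ell^{-1/4}\le\delta\le M$, $\cB$ is the set of points that are not
$\ell$-regular, $R_*=\ell^{50}$ and $R^*=\ell^{51}$.
\end{itemize}
A set is \emph{$\delta$-flat} if $|v|\le C\delta$ on it outside $\cB$.

\subsection{Backward characteristics}

A \emph{curve} is a piecewise $C^1$ graph over a time interval, whose finitely
many jumps are filled in by horizontal segments. Its \emph{defect} is
\[
M\int|dx-\lambda_1dt|+\int(|z_1|+\kappa D+1_\cB)\,dt .
\]
A \emph{$1$-characteristic} of duration $R$ is a curve of defect at most
$\delta^{2+8\sigma}R$. By \eqref{Y}, any curve of defect
$O(\delta^{2+8\sigma}R)$ satisfies
\begin{equation}\label{kin}
\int|dY_1-v_1dt|\le C\delta^{1+8\sigma}R+C\int|v|^2dt .
\end{equation}

\begin{lemma}\label{l:char}
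For a suitable choice of Riemann coordinates, the following hold at every
$p=(x_p,t_p)$ with $0\le t_p\le T$.
\begin{itemize}
\item[(i)] $w_1(p)\ge-M_0-M^{1+\sigma}$. If $t_p\le4M^{-3+36\sigma}$, then also
$w_1(p)\le M_0+M^{1+\sigma}$.
\item[(ii)] If $R_*\le R\le t_p$, there is a $1$-characteristic over
$[t_p-R,t_p]$ ending at $p$.
\item[(iii)] In setting (a), if $R\le4R^*$, it can be chosen so that the time
average of $w_1$ on it is at least $w_1(p)-M^{1+\sigma}$.
\item[(iv)] In setting (b), if $p\notin\cB$, it can be chosen so that this
average is at most $w_1(p)+\delta^2$. The same is true for the average over its
earlier half.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: a normal form.} Let $b_{ij}(w)$ be the matrix of $B$ in the basis
$\d_iW$. By \eqref{mod} and \eqref{est},
\[
(\d_t+\lambda_1\d_x)w_1=\big(b_{11}z_1+b_{12}z_2+\nabla w_1\cdot(P_x+Q)\big)_x
+\mathcal Q(z)+O(\kappa D^2),
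\]
where $\mathcal Q(z)=-\nabla^2w_1(\bar W)(\sum z_ir_i,\sum b_iz_ir_i)$.
Differentiating $F'\d_2W=\lambda_2\d_2W$ shows that the coefficient of $z_2^2$ in
$\mathcal Q$ is $b_2\,l_1F''(r_2,r_2)/(a_2-a_1)$, which is positive by (G).
Replacing $w_1$ by $w_1-Nw_1^2$ adds $2Nb_1z_1^2$ to $\mathcal Q$. We make this
replacement and its mirror image, with a large constant $N$, so that
$\mathcal Q\ge c(Nz_1^2+z_2^2)$.

Choose $\Theta(w)=O(|w|^2)$ with $\d_2\Theta=b_{12}/(\lambda_2-\lambda_1)$. Then
$(\d_t+\lambda_1\d_x)\Theta=-b_{12}z_2+\nabla\Theta\cdot\cV_x$. With $b=b_{11}$,
the function $\tilde w=w_1+\Theta_x$ therefore satisfies
\begin{equation}\label{nf}
\tilde w_t+\lambda_1\tilde w_x-(b\tilde w_x)_x
=(\tilde P_x+\tilde Q)_x+\mathcal Q(z)+O(\kappa D^2),
\end{equation}
where $\tilde P=O(D)$, $\tilde P_x=O(\kappa D)$ and $\tilde Q=O(D^2)$.

\emph{Step 2: the adjoint density.} Define $h(w)$ by
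$(\lambda_2-\lambda_1)\d_2h=h\,\d_2\lambda_1$ and $h(w_1,0)=1$. Then
$h_t+(\lambda_1h)_x=O(|z_1|+\kappa D)$. Let $G=hg$ be the probability density
that solves
\[
G_t+(\lambda_1G)_x+(bG_x)_x=0\quad(t<t_p),\qquad
g(x,t_p)=\text{const}\cdot\mathrm{sech}\frac{x-x_p}{\varrho}.
\]
We take $\varrho=M^{-3/4}$ in setting (a) and $\varrho=\ell^{1/2}$ in setting
(b). On bounded time intervals, $g/g(\cdot,t_p)$ is bounded above and below and
has bounded derivatives. This justifies the integrations by parts below. Put
$g_1=g_x/g$ and $g_2=g_{xx}/g$. With $\iint$ taken over $\R\times[t,t_p]$, set
\[
A(t)=\iint GD^2,\qquad A_i(t)=\iint Gz_i^2,\qquad I(t)=\iint G(g_1^4+g_2^2).
\]
The function $Z=-(\d_t+\lambda_1\d_x)\log g$ equals
$bg_2+O(D|g_1|+|z_1|+\kappa D)$, and
$-(\d_t+\lambda_1\d_x)g_1=Z_x+(\lambda_1)_xg_1$. In the derivative of
$J=\int h^{-1}gg_1^2$, the terms containing $(\lambda_1)_x$ cancel by the choice
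of $h$. What remains is
\[
-J'=\int\frac gh\Big[Z\big(g_1^2-2g_2+O(D|g_1|)\big)+O(|z_1|+\kappa D)g_1^2\Big].
\]
Integration by parts gives $\int gg_2g_1^2=\frac23\int gg_1^4$. By
Cauchy--Schwarz, this is at most $\frac32\int gg_2^2$. Since $b/h=b_1+O(M)$,
Young's inequality yields
\begin{equation}\label{fisher}
I\le C(\varrho^{-2}+A_1+\kappa^2A).
\end{equation}

\emph{Step 3: absorbing the errors.} The space-time gradient of $\log g$ is
$O(|g_1|+|g_2|+D)$. On a segment $[p',p'']$ of length $l\ge1$, separate the part
where it exceeds $1/l$. Gronwall's lemma gives
\[
g(p')\le Cg(p'')+Cl^3\int_{[p',p'']}g\,(g_1^4+g_2^2+D^2).
\]
Multiply \eqref{slave} by $G$, integrate, and use this inequality to move $G$
through the convolution and delay. As $\int K\jb y^4\le CT_0^4$, the error is
$O(M^2T_0^4)(A+I)(t-T_0)$. With \eqref{fisher} we obtain
\begin{equation}\label{A}
A\le C(A_1+A_2+\varrho^{-2}+A^\d),\qquad A^\d(t):=A(t-T_0)-A(t)\le M^3 .
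\end{equation}
Now test \eqref{nf} with $G$, and move the derivatives from $\tilde P$ and
$\tilde Q$ onto $G$. Since $|g_1|D^2\le\kappa(D^2+g_1^4)$,
\[
\Big[\int G\tilde w\Big]_t^{t_p}=\iint G\mathcal Q(z)+O(\sqrt{IA})+O(\kappa(A+I)).
\]
For $M$ small in terms of $N$, the constants in \eqref{fisher}, \eqref{A} and
$O(\sqrt{IA})$ do not depend on $N$. Fixing $N$ large, we conclude that
\begin{equation}\label{mono}
cA-C(\varrho^{-2}+A^\d)\le\Big[\int G\tilde w\Big]_t^{t_p}\le C(A+\varrho^{-2}).
\end{equation}
Testing \eqref{nf} in the same way with $G\tilde w$ gives
$A_1\le CM^2+C\kappa(A+I)$. Hence
\begin{equation}\label{trace}
A\le CM,\qquad A_1+I\le C\kappa M .
\end{equation}

In setting (a), $\int G\tilde w\,(t_p)=w_1(p)+O(M^{5/4-\sigma})$, and
$A(t)\le4M^{1+34\sigma}$ when $t_p-t\le4R^*$. So \eqref{mono} proves (i). In
setting (b), with $p\notin\cB$, we have $\int G\tilde w\,(t_p)=w_1(p)+O(1/\ell)$
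and $\int A^\d dt\le CT_0M$. So the average of $\int Gw_1$ over any time interval
of length at least $R_*/2$ is at most $w_1(p)+C/\ell$.

\emph{Step 4: the curves.} For $0<\alpha<1$, define $\Gamma_\alpha(t)$ by
$\int_{-\infty}^{\Gamma_\alpha(t)}G=\alpha$, and join $\Gamma_\alpha(t_p)$
horizontally to $p$. Then $\dot\Gamma_\alpha=\lambda_1+bG_x/G$, and averaging in
$\alpha$ is integration against $G$. By H\"older's inequality and \eqref{trace},
the mean defect without the term $1_\cB$ is at most
\[
C\big(M\varrho+M(\kappa M)^{1/4}R^{3/4}+(\kappa MR)^{1/2}\big).
\]
This is $O(M^{2+10\sigma}R)$ in (a) and $O(\ell^{-2}R)$ in (b). Also
$\iint G^5\le\int\|G\|_\infty^4dt\le CI$. By \eqref{bad}, the mean time spent in
$\cB$ within distance $CR$ of $p$ is thus $O((\ell^{10}R)^{4/5})=O(\ell^{-2}R)$.
A curve that goes farther has $\int|dx-\lambda_1dt|\ge R$.

By Markov's inequality, $\Gamma_\alpha$ is a $1$-characteristic except for a set
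of $\alpha$ of measure $O(M^{2\sigma})$ in (a) and $O(\delta^5)$ in (b). Since
$|w|\le M$, the averaged bounds of Step 3 now give (ii)--(iv).
\end{proof}

\subsection{Bending of characteristics}

For two points $p,p'$, with $p'$ later, let $[Y_1]$ and $[t]$ be the increments
between them. Their \emph{slope} is $[Y_1]/[t]$, and their \emph{cost} is
$c(p,p')=[Y_1]^2/(2[t])$. The slope of a curve is that of its endpoints. Consider
the form $\theta_1=\eta_1dx-(q_1-\nabla\eta_1\cdot\cV)dt$. By \eqref{eta1} and
\eqref{Y},
\begin{equation}\label{form}
\begin{aligned}
\theta_1&=\eta_1(dx-\lambda_1dt)+\big(\tfrac12v_1^2+b_1z_1+O(|v|^3+\kappa D)\big)dt\\
&=(v_1+O(|v|^2))\,dY_1+\big(-\tfrac12v_1^2+b_1z_1+O(|v|^3+\kappa D)\big)dt .
\end{aligned}
\end{equation}
The next lemma is an approximate Hopf--Lax formula.

\begin{lemma}\label{l:HL}
Let $R\ge R_*$, and let $\Omega$ be convex in the coordinates $(Y_1,t)$, of
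diameter $O(R)$. Suppose that its enlargement $\Omega'$ by $\delta^{1+8\sigma}R$
in $Y_1$ is $\delta$-flat. Put $e=C(\mu(\Omega')+\delta^{2+8\sigma}R)$. There is
a function $\Psi$ on $\Omega$ with these properties.
\begin{itemize}
\item[(i)] Along any curve or horizontal segment in $\Omega$, the increment of
$\Psi$ is within $e$ of $\int\theta_1$.
\item[(ii)] If $p,p'\in\Omega$ have slope $\zeta=O(\delta)$, then
$\Psi(p')-\Psi(p)\le c(p,p')+e$.
\item[(iii)] If they are also joined in $\Omega$ by a curve $\Gamma$ of defect
$O(\delta^{2+8\sigma}R)$, then
\[
\Psi(p')-\Psi(p)\ge c(p,p')+\frac12\int_\Gamma(v_1-\zeta)^2dt-e .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Define $\Psi$ by integrating $\theta_1$ along a fixed curve and then
horizontally. By \eqref{ent}, $|d\theta_1|\le C\,d\mu$. So Stokes' theorem gives
(i), even for curves in $\Omega'$. Part (iii) follows from the first line of
\eqref{form} and from \eqref{kin}.

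For (ii), average (i) over the translates of the segment $[p,p']$ in $Y_1$ by
amounts in $[0,y]$, where $y=\delta^{2+8\sigma}R/M$. The connecting horizontal
segments contribute $O(My)$. In the second line of \eqref{form}, we have
$v_1\zeta-v_1^2/2\le\zeta^2/2$. The cubic terms contribute $O(\delta^3R)$, by
flatness and \eqref{bad}. The term $b_1z_1$ is an $x$-derivative and contributes
$O(MR/y)$, up to a further term $O(\kappa D)$. By Cauchy--Schwarz, the terms
$O(\kappa D)$ contribute $O(\mu(\Omega')+\kappa^2R/y)$. Finally,
$(M+\kappa^2)R/y\le\delta^{2+8\sigma}R$ because $R\ge R_*$.
\end{proof}

To use this lemma we must improve the bound $\mu=O(\delta^2R)$ on thin strips. We
show that waves of the second family cannot lose much of their energy in a short
time. The mechanism is semiconcavity in time, as in \cite{BC}.

\begin{lemma}\label{l:strip}
Let $R\ge R^*$, let $\mathcal I\subset[0,T]$ be an interval of length $O(R)$, and
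let $\Sigma=\{t\in\mathcal I,\ |Y_1|\le N\delta R\}$ with $N\ge1$ fixed. If
$\delta<M$, assume that the set of points with $Y_1\le6N\delta R$ within distance
$\delta^\sigma R$ of $\Sigma$ lies in $\{0<t<T\}$ and is $\delta$-flat. Then
$\mu(\Sigma)\le C_N\delta^{2+4\sigma}R$.
\end{lemma}

\begin{proof}
If $\delta=M$, we work in setting (a). Put
$L=\max(2N\delta R,M^{-3+44\sigma})$ and $\tau=\delta^{-4\sigma}L$. Then
$R_*\le\tau\le C\delta^{4\sigma}R$. In setting (a), Lemma \ref{l:ent}(i) lets us
discard the parts of $\Sigma$ within time $O(\tau)$ of $0$ or $T$. By Lemma
\ref{l:ent}, with a cutoff layer of width $L$ in setting (b), the set
\[
\Pi=\{-C\tau\le Y_1\le2L,\ \mathrm{dist}(t,\mathcal I)\le C\tau\}
\]
has $\mu(\Pi)\le C\delta^2R$.

Apply Lemma \ref{l:ent}(ii) to $\varphi=(1-|Y_1|/L)_+\varphi_2(Y_2)$, where
$\varphi_2(Y_2)=1$ on $\Sigma$ and $\varphi_2$ falls to zero over a length $L$.
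We have $\eta\,\d_tY_1+q\,\d_xY_1=\frac\Delta2v_2^2+O(|v|^3+D)$. On the line
$Y_2=y$, let $p_-,p_c,p_+$ be the points where $Y_1=-L,0,L$. Then
\begin{equation}\label{tent}
c\,\mu(\Sigma)\le\frac\Delta L\int\varphi_2(y)E(y)\,dy+C\delta^{2+4\sigma}R,\qquad
E(y)=\frac12\int_{p_-}^{p_c}v_2^2dt-\frac12\int_{p_c}^{p_+}v_2^2dt .
\end{equation}
Here we used that $\varphi_2'$ contributes $O(\delta^2L)$, and that
\begin{equation}\label{junk}
\frac1L\iint_{\mathrm{supp}\,\varphi}(|v|^3+\delta^2|v|+D)
\le C\delta^3R+CMRL^{-1/2}\le C\delta^{2+4\sigma}R .
\end{equation}

Take a $2$-characteristic of duration $\tau$ ending at $p_c$, and let $p_b$ be
its starting point. By \eqref{kin} and flatness, it stays in
$|Y_2-y|\le C\delta\tau$. Apply the mirror image of Lemma \ref{l:HL} on a
rectangle in $(Y_2,t)$ of this width, contained in $\Pi$ and containing the curve
and $p_\pm$. Call its error $e(y)$. By Fubini's theorem,
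\[
\int\varphi_2(y)e(y)\,dy\le C\delta\tau\mu(\Pi)+C\delta^{2+8\sigma}\tau R
\le C\delta^{2+8\sigma}\tau R .
\]
Up to terms covered by \eqref{junk}, parts (i)--(iii) of that lemma give
\begin{align*}
E(y)&\le\Psi(p_+)+\Psi(p_-)-2\Psi(p_c)+Ce(y)\\
&\le c(p_b,p_+)+c(p_b,p_-)-2c(p_b,p_c)+Ce(y).
\end{align*}
The three costs have the same numerator, which is $O(\delta^2\tau^2)$. The times
from $p_-$ to $p_c$ and from $p_c$ to $p_+$ are both
$L/\Delta+O(\int_{p_-}^{p_+}(|v|+D)dt)$. So, again up to terms covered by
\eqref{junk}, $E(y)\le C\delta^2L^2/\tau+Ce(y)$. Inserting this in \eqref{tent}
proves the lemma.
\end{proof}

\begin{corollary}\label{c:bend}
Under the hypotheses of Lemma \ref{l:strip}, suppose $|\mathcal I|\ge R$. Let
$\Gamma$ be a curve over $\mathcal I$, contained in $\{|Y_1|\le N\delta R/2\}$,
with defect $O(\delta^{2+8\sigma}R)$ and slope $\zeta$.
\begin{itemize}
\item[(i)] In the coordinates $(Y_1,t)$, $\Gamma$ stays within
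$C\delta^{1+2\sigma}R$ of its chord.
\item[(ii)] If $\delta=M$ and $\mathcal I=[0,R]$, then
$w_1^*+\zeta/(\d_1\lambda_1)^*\le M_0+CM^{1+2\sigma}$.
\end{itemize}
\end{corollary}

\begin{proof}
Lemma \ref{l:HL} applies with $e=O(\delta^{2+4\sigma}R)$. Its parts (ii) and
(iii) give $\int_\Gamma(v_1-\zeta)^2\le4e$, and (i) follows from \eqref{kin}. For
(ii), compare $\Gamma$ with the path that first moves right by
$y=M^{1+2\sigma}R$ along $t=0$ and then goes straight to the endpoint. This gives
$\zeta y\le\int v_1\,dY_1+y^2/(2R)+CM^2y+3e$, where the integral is over the
horizontal segment. On that segment $w_1\le M_0$.
\end{proof}

\subsection{Nonlinear iteration}

Write $s=t_0-t$ for backward time from $p_0$. A \emph{chain} is a concatenation
of $1$-characteristics, issued backward from $p_0$, over the intervals
$s\in[0,R_0]$, $[R_0,2R_0]$, $[2R_0,4R_0],\dots$, where $t_0/R_0$ is a power of
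two. Corollary \ref{c:bend}(i), applied to two consecutive pieces, bounds the
difference of their slopes.

With $\delta=M$, these differences add up to $O(M^{1+2\sigma}\log t_0)$. The next
proposition removes the logarithm. Put $\rho=w_1-w_2$ and $\gamma=\sigma/8$.

\begin{proposition}\label{key}
Let $\ell^{-1/4}\le\delta\le M$ and $\log\ell\le\delta^{-\sigma/2}$. Suppose that
$p_0$ is $\ell^{100}$-regular, and that $\rho\le\rho(p_0)+\delta$ at all
$\ell$-regular points. Then either $\rho(p_0)\le2M_0+M^{1+\sigma/2}$, or
$\rho\ge\rho(p_0)-3\delta^{1+\gamma}$ at some $\ell^{10000}$-regular point.
\end{proposition}

\begin{proof}
We work in setting (b). Let $S=\min(t_0,\ell^{200000+2/\gamma})$ and
\[
\mathcal C=\{0<s\le S,\ Y_1\le s,\ Y_2\ge-s\}.
\]
Note that $Y_2-Y_1=\Delta s+O(M(s+|Y_1|))$. Let $H\ge M$ be the least number such
that, with $\beta(s)=H\big(s/(M^3S)\big)^\gamma$,
\begin{equation}\label{barrier}
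-v_1\le\max\Big(\delta^{1+\gamma},\beta(s),\frac{10Y_1}s\Big),\qquad
v_2\le\max\Big(\delta^{1+\gamma},\beta(s),-\frac{10Y_2}s\Big)
\end{equation}
on $\mathcal C\setminus\cB$. It exists because $|v|\le C\ell^{-100}$ on
$\mathcal C\cap\{s\le\ell^{99}\}$. We shall prove that $H=M$.

\emph{Step 1: flatness and the central chain.} The hypothesis on $\rho$ turns the
one-sided bounds \eqref{barrier} into two-sided ones. With
$\delta(s)=\min(M,\delta+\beta(s))$,
\begin{equation}\label{flat}
|v|\le C\big(\delta(s)+(Y_1)_+/s\big)\qquad
\text{on }(\mathcal C\setminus\cB)\cap\{Y_2\ge0\}.
\end{equation}
Take a chain with $\ell^{60}\le R_0\le2\ell^{60}$. We claim that, along it,
\begin{equation}\label{chain}
|Y_1|\le\delta(s)^{1+\sigma}s\qquad\text{if }R_0\le s\le S\text{ and }\beta(s)\le1 .
\end{equation}
For $s\le\ell^{70}$ this follows from \eqref{kin}, and the slopes are
$O(\delta^{1+8\sigma})$. Suppose it holds up to $R_j=2^jR_0$. By \eqref{flat},
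\eqref{kin} and Gronwall's lemma, $|Y_1|\le C\delta(R_j)R_j$ on the next piece.
Corollary \ref{c:bend}(i) applies with parameter $\delta(R_j)$: if this is less
than $M$, then $R_j\le M^3S$ and \eqref{flat} supplies the flatness. So the slope
changes by $O(\delta(R_j)^{1+2\sigma})$, and the piece stays within
$O(\delta(R_j)^{1+2\sigma}R_j)$ of its chord. The induction closes because
\[
\sum_{R_j\le s}\delta(R_j)^{1+2\sigma}\le C\delta^{1+2\sigma}\log S
+C\min(M,\beta(s))^{1+2\sigma}\log\frac1M=o\big(\delta(s)^{1+\sigma}\big).
\]

\emph{Step 2: a nearly extremal point.} Suppose $H>M$. Then \eqref{barrier} fails
when $H$ is replaced by $\max(M,H/2)$. By symmetry, we may assume that the first
inequality fails, at a regular point $p$ with $s=r$. Put $\xi=-v_1(p)\le M$ and
$\delta'=\min(M,\xi^{1-2\gamma})$. Then
\[
r\ge\ell^{99},\qquad Y_1(p)<\xi r/10,\qquad \xi>\delta^{1+\gamma},\qquad
\max(\delta,\xi)\le\delta',\qquad r/\xi^2\le MS .
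\]
The last bound holds because $M\ge\xi>M(r/(M^3S))^\gamma$. For $s\le r/\xi^2$ we
have $\beta(s)\le2\xi^{1-2\gamma}$, and so $\delta(s)\le3\delta'$. In this range,
\eqref{chain} gives $Y_1=o(\xi s)$ on the central chain. All points used in Steps
3 and 4 have $s=O(r/\xi)$ for the present $r$, so they lie in this range.

\emph{Step 3: moving the point to the edge.} Let $C_1$ be a large constant, and
suppose $y:=-Y_1(p)>C_1\delta'r$. Follow a $1$-characteristic backward from $p$
for the time $R'=y/(C_1\delta')$. While $|Y_1+y|\le y/2$, the curve can lie in
$\{Y_2<0\}$ only for $s\le Cy$. By \eqref{kin} and \eqref{flat}, $Y_1$ changes by
at most $CMy+C\delta'R'\le y/4$. So $|Y_1+y|\le y/2$ throughout. If we choose the
curve by Lemma \ref{l:char}(iv), its earlier half contains a regular point with
$v_1\le-\xi+C\delta^2$. We replace $p$ by this point, and $r$ by its value of
$s$, which is $O(r/\delta')$. In all cases we now have a regular point $p$, at
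$s=r$, with
\[
v_1(p)\le-\tfrac9{10}\xi,\qquad -C\delta'r\le Y_1(p)\le\xi r/10 .
\]

\emph{Step 4: the contradiction.} Let $R''=C_2\delta'r/\xi$, with $C_2$ large. By
Lemma \ref{l:char}(iv), there is a backward $1$-characteristic from $p$, of
duration $R''$, on which the average of $v_1$ is at most $-\frac45\xi$. As long as
$Y_1\le\xi s/2$ on it, \eqref{flat} and \eqref{kin} give
\begin{equation}\label{move}
Y_1-Y_1(p)=-\int_r^sv_1\,ds+o(\xi r),\qquad
|Y_1-Y_1(p)|\le C\delta'(s-r)+o(\xi r).
\end{equation}
For large $C_2$, the curve must therefore reach the line $Y_1=\xi s/2$. Let $p'$,
at $s=R$, be the first point where it does. Let $\bar p$ and $\bar p'$ be points
of the central chain at $s=r/10$ and $s=R$.

Both arcs lie in $\Omega=\{r/10\le s\le r+R'',\ |Y_1|\le C\delta's\}$. By
\eqref{flat}, and by Lemma \ref{l:strip} on dyadic intervals, Lemma \ref{l:HL}
applies on $\Omega$ with parameter $\delta'$ and
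\[
e\le C(\delta')^{2+4\sigma}R''=o(\xi^2r).
\]
Let $y,y',\bar y,\bar y'$ be the values of $Y_1$ at $p,p',\bar p,\bar p'$. Then
$y\le\xi r/10$, $y'=\xi R/2$, $\bar y=o(\xi r)$ and $\bar y'=o(\xi R)$. By
\eqref{move}, $|\bar y'-y|\le y'-y\le C\delta'(R-r)$. So the slopes from $p'$ and
$\bar p'$ to $p$ and $\bar p$ are all $O(\delta')$. Lemma \ref{l:HL}(ii),(iii)
gives
\[
c(p',p)+c(\bar p',\bar p)-c(\bar p',p)-c(p',\bar p)\le4e .
\]
Put $\zeta=(y'+\bar y')/R=(\frac12+o(1))\xi$. The left side equals
\[
\frac{y'-\bar y'}2\Big(\frac{\zeta r-2y}{R-r}-\frac{\zeta r/10-2\bar y}{R-r/10}\Big)
\ge\frac{\xi^2r}{20}.
\]
This is a contradiction. Hence $H=M$.

\emph{Step 5: conclusion.} Now $\beta(S)\le1$. If $S=t_0$, then \eqref{chain}
shows that the last piece of the central chain has slope $O(M^{1+\sigma})$.
Corollary \ref{c:bend}(ii) gives $w_1(p_0)\le M_0+CM^{1+\sigma}$. By symmetry,
the same bound holds for $-w_2(p_0)$. This gives the first alternative.

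If $S<t_0$, consider the part of $\{Y_1\le0\le Y_2\}$ where
$\frac12\ell^{200000}\le s\le\ell^{200000}$. There
$\beta\le\ell^{-2}\le\delta^{1+\gamma}$. By \eqref{bad}, this set contains an
$\ell^{10000}$-regular point. At that point, \eqref{barrier} gives the second
alternative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Set $\ell_n=M^{-4\cdot100^n}$ and $\delta_n=M^{(1+\gamma/2)^n}$. For small $M$,
every pair $(\ell_n,\delta_n)$ satisfies the numerical conditions of Proposition
\ref{key}. Let $\rho_*=2M_0+M^{1+\sigma/2}$, and let $\rho_n$ be the maximum of
$\rho_*$ and the supremum of $\rho$ over $\ell_n$-regular points. The sequence
$\rho_n$ is nonincreasing, and it equals $\rho_*$ once $\ell_n>T$.

We claim that $\rho_n-\rho_{n+1}\le\delta_n/2$. This holds for $n=0$, since
$|w|\le M/10$. Assume it for $n$. If $\rho_{n+1}=\rho_*$, there is nothing more
to prove. Otherwise, choose an $\ell_{n+1}$-regular point $p_0$ with
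$\rho(p_0)>\max(\rho_*,\rho_{n+1}-\delta_n^2)$. Proposition \ref{key} applies, and
its first alternative is excluded. Thus
\[
\rho_{n+1}-\rho_{n+2}\le\delta_n^2+3\delta_n^{1+\gamma}\le\delta_{n+1}/2 .
\]
Summing gives $\rho_1\le2M_0+o(M)$. Lemma \ref{l:char}(i) and its mirror image
give $-w_1,w_2\le M_0+o(M)$ everywhere. Hence $w_1\le3M_0+o(M)$ at all
$\ell_1$-regular points.

Now let $p_0$ be arbitrary, and work in setting (a). By Lemma \ref{l:char}(i), we
may assume $t_0>4R^*$. Take a chain with $R^*\le R_0\le2R^*$, whose first piece is
given by Lemma \ref{l:char}(iii). Stop it when it reaches $t=0$, or after the
first piece of duration at least $\ell_1^{60}$. It has $O(\log(1/M))$ pieces, so
all their slopes are at least $-o(M)$ by Corollary \ref{c:bend}(i).

If the chain reaches $t=0$, Corollary \ref{c:bend}(ii) gives
$w_1(p_0)\le M_0+o(M)$. Otherwise, choose its last piece in setting (b), with
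$\ell=\ell_1$ and $\delta=M$. By \eqref{kin}, this piece contains an
$\ell_1$-regular point where $w_1\ge w_1(p_0)-o(M)$. In both cases
$w_1(p_0)\le3M_0+o(M)$. The same holds for $-w_2$ by symmetry.

Return to the original origin of time. With Lemma \ref{l:layer}, \eqref{early} and
\eqref{equiv}, we have shown that \eqref{boot} implies
\[
\|d_{u(t)}\|_\infty\le CE_0+o(M)\qquad(0\le t\le T),
\]
uniformly in $T$. Take $M=C'E_0$, with $C'$ large and then $E_0$ small. The right
side is then at most $c_0M/2$. By local theory, \eqref{boot} holds for short
times, the solution is continuous in $L^\infty$ for $t>0$, and it exists as long
as it is bounded. So \eqref{boot} holds for all time. Finally, \eqref{phase}
holds with $\psi=\phi/\bar k-x$ plus a constant, because the observables
$u-U(\phi;\bar W)$, $\phi_x-\bar k$ and $\phi_t$ vanish on the translates of
$\bar u$.
\end{proof}

\appendix
\section{Appendix: Proof of Theorem \ref{L2}}\label{a:L2}

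Section \ref{s:red} does not use (G). Neither does the construction of the convex
entropy, if we take $v=w$. Fix a small $M$, and let $E=\|d_{u_0}\|_{L^2}$.

Partition $\R$ into intervals of length $X/2$, and choose in each a point where
$d_u$ is at most its mean. The windows around consecutive points overlap in a
full period. So for each $x$ there is $h$ such that
\[
|u(y)-\bar u(y+h)|\le C\int_{|x'-x|\le|y-x|+2X}d_u(x')\,dx' .
\]
It follows that $\|d_u\|_\infty\le C\|d_u\|_{L^2}$ and
$|w|+D_0\le C\jb\cdot^{-10}*d_u$. Comparing $u$ with these translates by the usual
parabolic estimate gives $\|d_{u(t)}\|_{L^2}\le Ce^{Ct}E$ while \eqref{boot}
holds. This covers $t\le3T_0$ and shows that the norms below are finite.

Integrate \eqref{ent} over $\R\times[2T_0,t]$. By \eqref{slave},
$\iint D^2\le C\iint|z|^2+C_ME^2$, so the term $O(\kappa D^2)$ is absorbed. Hence
$\|w(t)\|_{L^2}\le C_ME$. Next,
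\[
\|z\|_{L^2}^2\le\|w\|_{L^2}\|z_x\|_{L^2}\le C\kappa\|w\|_{L^2}\|D\|_{L^2}.
\]
Lemma \ref{l:lin} then gives
$\|D_0(t)\|_{L^2}\le C_ME+\frac12\|D_0(t-T_0)\|_{L^2}$. By \eqref{equiv},
$\|d_{u(t)}\|_{L^2}\le C_ME$ as long as \eqref{boot} holds. For small $E$ this
improves \eqref{boot}, which therefore holds for all time. \qed

\end{document}
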